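\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb,amsmath,amsfonts}
\usepackage{fullpage}

\newcommand\sC{{\mathcal C}}
\newcommand\sD{{\mathcal D}}
\newcommand\sH{{\mathcal H}}
\newcommand\sI{{\mathcal I}}
\newcommand\sL{{\mathcal L}}
\newcommand\sR{{\mathcal R}}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\De{\Delta}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ra}{\rightarrow}
\newcommand{\dset}{\delta_{\rm set}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Syz}{Syz}
\DeclareMathOperator{\reg}{reg}

\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{defin}[equation]{Definition}
\newtheorem{remarkk}[equation]{Remark}
\newenvironment{rem}{\begin{remarkk}\rm}{\end{remarkk}}
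\newcommand{\Proof}{{\it Proof. }}

\begin{document}

\title[Equations of Chow varieties]{Chow varieties and equations of doubly exponential degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section*{Introduction}

Cayley \cite{cayley} described a space curve by a single equation, that of the lines which meet it. Chow and van der Waerden \cite{cvdw} did the same for every effective cycle of dimension $r$ and degree $d$ in $\PP^n$. They proved that the resulting Chow forms fill a closed subset of a projective space, the {\bf Chow variety} $\sC_{r,d}(\PP^n)$. Finding the equations of this variety is a classical problem (see \cite{G-M} and \cite[Chapter 4]{gkz}).

The problem has two versions. For a projective variety $X$, let $\dset(X)$ be the least integer such that forms of at most that degree define $X$ as a set. Let $\delta(X)$ be the least integer such that they define $X$ as a reduced scheme. The homogeneous ideal of $X$ then has a minimal generator of degree at least $\delta(X)$.

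Hypersurfaces ($r=n-1$) need no equations. For $r=0$ the Chow forms are the products of linear forms. Brill's equations, of degree $d+1$, define them as a set (see \cite{gkz}, \cite{guan}, \cite{rsw}), and the theory of multisymmetric polynomials bounds $\delta$ by a polynomial in $d$ (see \cite{domokos}).

In the remaining cases, $1\leq r\leq n-2$, set theoretic equations are in \cite{cvdw}. Green and Morrison \cite{G-M} characterized Chow forms by differential conditions, quadratic and cubic in the form, which have to hold on its zero set. They asked whether such conditions yield the full ideal. Catanese \cite{catanese} raised the question whether Chow varieties can be defined by equations of degree 2 and 3. He showed that a larger variety, that of the Cayley forms of curves and surfaces in $\PP^3$, has a model which is the zero set of a system of quadrics. B\"urgisser, Kohn, Lairez and Sturmfels \cite{bkls} computed the first nontrivial case: the ideal of $\sC_{1,2}(\PP^3)$ is generated by cubics, and for $d=2$ Cayley's differential equation does give a radical ideal.

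The main result of this paper (theorem \ref{main}) is that the equations of large degree Chow varieties are of an entirely different size. There is an absolute constant $c>0$ such that
$$\delta\big(\sC_{r,d}(\PP^n)\big)\ \geq\ 2^{2^{c\sqrt d}}$$
for all large $d$ and all $r,n$ with $1\leq r\leq n-2$. This includes Cayley's case of space curves, where equations of such a degree are needed already near the Chow form of a smooth connected curve. For fixed $n$ the bound has the correct shape, since there is an upper bound which is doubly exponential in a power of $d$ (corollary \ref{regularity}).

The same lower bound holds for a suitable irreducible component. Hence components of the Chow varieties of space curves are counterexamples to the Eisenbud--Goto conjecture, first disproved by McCullough and Peeva \cite{mp}: their regularity is not bounded by any polynomial in their degree. The bound also holds for Catanese's variety of Cayley forms (corollary \ref{cayleyforms}). Thus his quadrics define a non reduced scheme for all large $d$, and the question of Green and Morrison has a negative answer.

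The second result (theorem \ref{set}), which is much more elementary, is that the set theoretic problem has a linear answer:
$$\lfloor d/2\rfloor+2\ \leq\ \dset\big(\sC_{r,d}(\PP^n)\big)\ \leq\ d+1\qquad (d\geq 3,\ \ 0\leq r\leq n-2).$$
For $d\geq 4$, therefore, equations of degree 2 and 3 do not even define the underlying set.

The closest precedent for the main result is Vakil's Murphy's law \cite{vakil}, based on Mn\"ev's theorem \cite{mnev}. It produces arbitrary singularities on parameter spaces of curves in projective spaces of large dimension, and of surfaces in $\PP^4$. It does not cover space curves. Moreover a singularity type alone says nothing about $\delta$, because every projective variety is cut out by quadrics in some embedding. We prove a quantitative statement in $\PP^3$ (theorem \ref{universal}): a germ whose equations can be computed in $\sigma$ operations is a retract of a germ of $\sC_{1,d}(\PP^3)$ with $d=O(\sigma^2)$, and the inclusion has controlled degree. Retractions were used for Murphy's law by Jelisiejew \cite{jel}.

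The geometric point is lemma \ref{rigid}. Place a configuration of lines on a smooth surface of high degree, and give different multiplicities to lines which meet. Then every deformation of the resulting curve preserves all the lines and all the incidences. Linkage \cite{ps} transfers this property to a smooth curve. We apply the construction to the Rees-like algebras \cite{mp} of the ideals of Mayr and Meyer \cite{mm}, \cite{bs}, which are easy to define as sets and hard to define as schemes.

We do not determine the best power of $d$ in the double exponential, nor the exact value of $\dset$.

\section{Notation and preliminaries}

We work over $\CC$. Varieties are reduced but may be reducible, and germs are taken in the Euclidean topology. The constants $c,c_1,c_2,\dots$, and those implied by $O(\ )$, are absolute unless the contrary is said.

For a point $p$ of a projective variety $X\subset\PP^N$, let $\delta(X,p)$ be the least $\delta$ such that the forms of degree $\leq\delta$ vanishing on $X$ generate the ideal of $X$ in $\hol_{\PP^N,p}$. Thus $\delta(X)=\max_p\delta(X,p)$.

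\subsection{Chow forms}

Let $\PP^n=\PP(V)$. We denote by $W_d=W_{r,d}(V)$ the space of polynomials $\Phi(u_0,\dots,u_r)$, in arguments $u_i\in V^\vee$, such that $\Phi(gu)=\det(g)^d\,\Phi(u)$ for $g\in GL_{r+1}$. These are the forms of degree $d$ in $u_0\wedge\dots\wedge u_r$, taken modulo the Pl\"ucker relations. Since $GL_{r+1}$ is connected, each irreducible factor of $\Phi$ lies in some $W_{d'}$.

The Chow form $\Phi_Z$ of an irreducible variety $Z$ of dimension $r$ is the irreducible polynomial which vanishes exactly when $u_0,\dots,u_r$ have a common zero on $Z$. The definition extends multiplicatively to effective cycles. The points $[Z]:=[\Phi_Z]$, for $Z$ of degree $d$, form the variety $\sC_{r,d}(\PP^n)\subset\PP(W_d)$. A non zero $\Phi\in W_d$ is thus a Chow form if and only if its zero set consists of the $u$ having a common zero on some fixed closed set of pure dimension $r$.

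\begin{lem}\label{cone}
Let $\PP^{n'}=\PP(V')$, and assume $r'\leq r$ and $n'-r'\leq n-r$. There are linear maps
$$\gamma\colon W_{r',d}(V')\ra W_{r,d}(V),\qquad \pi\colon W_{r,d}(V)\ra W_{r',d}(V')$$
with $\pi\gamma={\rm id}$, such that $\gamma$ sends Chow forms to Chow forms, and $\pi$ sends a Chow form to a Chow form or to zero.
\end{lem}

\Proof
Write $V=V'\oplus V''\oplus V'''$ with $\dim V''=r-r'$, and let $v_1,\dots,v_{r-r'}$ be a basis of $(V'')^\vee$. Contraction with the dual basis, followed by restriction to $V'$, gives a linear map $\La^{r+1}V^\vee\ra\La^{r'+1}(V')^\vee$ which preserves decomposable vectors. Let $\gamma$ be the pull back under this map, and put
$$(\pi\Phi)(u_0,\dots,u_{r'})=\pm\Phi(u_0,\dots,u_{r'},v_1,\dots,v_{r-r'}),$$
with the sign chosen so that $\pi\gamma={\rm id}$.

The form $\gamma\Phi_{Z'}$ vanishes exactly when the $u_i$ have a common zero on the join of $Z'$ and $\PP(V'')$. If $\pi\Phi_Z\neq0$, then $Z\cap\PP(V'\oplus V''')$ has pure dimension $r'$ and misses $\PP(V''')$. In this case $\pi\Phi_Z$ vanishes exactly when the $u_i$ have a common zero on the projection of this set to $\PP(V')$.
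\qed

\begin{rem}\label{division}
We shall divide forms by Cramer's rule. Let $A(x)\in W_{d+a}$ and $B(x)\in W_a$ be polynomial functions of degree $\leq e$ of some parameters $x$, with $B(x^0)\neq0$. Choose a linear map $\tau\colon W_{d+a}\ra W_d$ such that $M(x)\colon\Phi\mapsto\tau(B(x)\Phi)$ is invertible at $x^0$. Then $\det M$ and ${\rm adj}(M)\,\tau(A)$ have degree $\leq e\dim W_d$, and
$${\rm adj}(M)\,\tau(A)=\det M\cdot A/B$$
at every $x$ near $x^0$ for which $B(x)$ divides $A(x)$. The same formula applies to holomorphic families.
\end{rem}

\subsection{Cycles near a smooth curve}

The following fact is well known. We recall the argument, because we need it on the Chow variety itself and not only on its normalization.

\begin{lem}\label{family}
Let $C\subset\PP^3$ be a smooth curve, and let $T$ be a small neighbourhood of $[C]$ in $\sC_{1,d}(\PP^3)$. The cycles $C_t$, $t\in T$, are smooth curves, and they are the fibres of a closed analytic subspace of $T\times\PP^3$ which is smooth over $T$.
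\end{lem}

\Proof
Normalize the Chow forms $\Phi_t$ by fixing one coefficient. Take general affine coordinates $x,y,z$ centred at a point $p\in C$, and put
$$P_t(\alpha,\beta)=\Phi_t(x-\alpha,y-\beta),\qquad P'_t(\alpha,\beta)=\Phi_t(x-\alpha,z-\beta).$$
For $t=[C]$ these are the equations of two general plane projections of $C$, so their derivatives with respect to $\beta$ do not vanish at the origin. In a suitable polydisc $U$ around $p$, the equations $P_t(x,y)=P'_t(x,z)=0$ therefore define a graph $y=\eta(t,x)$, $z=\zeta(t,x)$, with $\eta,\zeta$ holomorphic.

The set $C_t\cap U$ lies in this graph. It is not empty, since the support of a cycle varies continuously with its Chow form, so it is the whole graph. It has multiplicity one, since the zeros of $P_t$ are simple. Finitely many such $U$ cover $C$, and hence all nearby $C_t$.
\qed

\subsection{Retracts}

\begin{defin}
Let $Y\subset\CC^q$ and $X\subset\PP(W)$ be varieties. We say that $(Y,y^0)$ is a {\bf retract of degree} $\leq e$ of $(X,p)$ if there are a polynomial map $\varphi\colon\CC^q\ra W$ of degree $\leq e$ and a holomorphic map germ $\rho\colon(X,p)\ra(Y,y^0)$ such that

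i) $\varphi(y^0)\neq0$ and $[\varphi(y^0)]=p$,

ii) $[\varphi(y)]\in X$ and $\rho([\varphi(y)])=y$ for all $y\in Y$ near $y^0$.
\end{defin}

Since $X$ and $Y$ are reduced, all of this can be checked on points. Nevertheless it gives information on ideals.

\begin{lem}\label{retract}
Let $(Y,0)$ be a retract of degree $\leq e$ of $(X,p)$. Assume that the ideal $I$ of $Y$ in the ring of convergent power series is contained in the square of the maximal ideal $\mm$. Then $I$ is generated by polynomials of degree $\leq e\,\delta(X,p)$.
\end{lem}

\Proof
Let $E_j$ be forms of degree $\leq\delta(X,p)$ generating the ideal of $X$ at $p$. They also generate the ideal of all holomorphic germs vanishing on $X$, because the analytic space associated with a variety is reduced. Let $J\subset I$ be the ideal generated by the polynomials $E_j\circ\varphi$.

Extend $\rho$ to a holomorphic germ $\tilde\rho\colon(\PP(W),p)\ra(\CC^q,0)$, and set $\theta=\tilde\rho\circ[\varphi]$. The components of $\theta-{\rm id}$ lie in $I\subset\mm^2$. So $\theta$ is an automorphism of $(\CC^q,0)$ which is the identity on $Y$, and $\theta^*I=I$. For $h\in I$ the function $h\circ\tilde\rho$ vanishes on $X$, whence $\theta^*h\in J$. We conclude that $I=\theta^*I\subset J$.
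\qed

\subsection{Linkage}

We use the following facts from \cite{ps} (see also \cite{migliore}). Let $A$ be a Cohen--Macaulay subscheme of pure codimension 2 in a manifold, contained in a complete intersection $Z=\{G_1=G_2=0\}$. The linked scheme $B$, defined by $\sI_Z:\sI_A$, is Cohen--Macaulay of pure codimension 2. The scheme linked to $B$ is $A$, and $Z=A+B$ as cycles. If locally $\sI_A=(f,g)$ and $G_i=\alpha_if+\beta_ig$, then
\begin{equation}\label{colon}
\sI_B=(G_1,\ G_2,\ \alpha_1\beta_2-\alpha_2\beta_1).
\end{equation}
For curves in $\PP^3$, with $\deg G_i=k_i$ and $j'=k_1+k_2-4-j$, one has
\begin{equation}\label{rao}
H^0(\sI_B(j))/H^0(\sI_Z(j))\cong H^1(\hol_A(j'))^\vee,\qquad H^1(\sI_B(j))\cong H^1(\sI_A(j'))^\vee.
\end{equation}

\section{Scheme theoretic equations for Chow varieties}

We can now state the main result.

\begin{theo}\label{main}
There are constants $c>0$ and $d_0$ with the following property. For $d\geq d_0$ and $1\leq r\leq n-2$, the Chow variety $\sC=\sC_{r,d}(\PP^n)$ has a point $p$ and an irreducible component $X\ni p$ such that
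$$\delta(\sC,p)\geq 2^{2^{c\sqrt d}},\qquad \delta(X,p)\geq 2^{2^{c\sqrt d}}.$$
For $r=1$ and $n=3$, one can take $p=[C]$ with $C$ a smooth connected curve not contained in a plane.
\end{theo}

The proof has three parts. Part I shows that spaces of configurations of lines are retracts of Chow varieties of space curves. Part II encodes systems of polynomial equations by such configurations. Part III chooses the system.

\subsection{Part I: from configurations of lines to smooth curves}

\begin{defin}
A configuration $\La=(L_1,\dots,L_m)$ of distinct lines in $\PP^3$ is {\bf admissible} if no three of the lines pass through one point, and each line meets at most $20$ of the others. We write $i\sim j$ if $i\neq j$ and $L_i$ meets $L_j$. We denote by $\sR(\La)\subset G(1,3)^m$ the variety of the $(L_1',\dots,L_m')$ such that $L_i'$ meets $L_j'$ whenever $i\sim j$.
\end{defin}

For $\la=(\la_i,\la_i')_{i}\in(V^\vee)^{2m}$ let $L_i(\la)=\{\la_i=\la_i'=0\}$ and $L(\la)=(L_i(\la))_i$. Fix any $\la^0$ with $L(\la^0)=\La$.

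\begin{prop}\label{curves}
There is a constant $c_1$ such that, for every admissible $\La$ and every $d\geq c_1m^2$, there exist

1) a smooth connected curve $C\subset\PP^3$ of degree $d$, not contained in a plane,

2) a holomorphic germ $\rho\colon(\sC_{1,d}(\PP^3),[C])\ra(\sR(\La),\La)$,

3) a polynomial map $\varphi\colon(V^\vee)^{2m}\ra W_d$ of degree $\leq d^{c_1}$, with $[\varphi(\la^0)]=[C]$,

\noindent with the following property. If $\la$ is near $\la^0$ and $L(\la)\in\sR(\La)$, then $\varphi(\la)$ is a Chow form and $\rho([\varphi(\la)])=L(\la)$.
\end{prop}

\Proof
{\bf Step 1: numerical choices.}
Choose, one after the other, integers $a_i\in\{1,\dots,21\}$ such that
$$a_i\neq a_j\quad\text{whenever } i\sim j,$$
and let $a'\leq21m$ be their sum. In order to reach the degree $d$ exactly, put
$$k=\lceil\sqrt{d+a'}\,\rceil,\qquad k'=\lfloor\sqrt{k^2-d-a'}\,\rfloor,\qquad k_1=k-k',\qquad k_2=k+k'.$$
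Then $m':=k_1k_2-d-a'$ satisfies $0\leq m'\leq2k'\leq2\sqrt{2k}$.

Add to $\La$ another $m'$ general lines, each with $a_i=1$. It suffices to construct $\rho$ and $\varphi$ for the enlarged configuration, since we can then forget the new lines in $\rho$ and keep them fixed in $\varphi$. From now on $\La$ denotes the enlarged configuration, and $a:=\sum a_i=a'+m'$. If $c_1$ is large enough, we have
$$k_1k_2=d+a,\qquad k_2\geq k_1\geq400a.$$
We set $s=300a$.

\medskip
{\bf Step 2: a curve made of multiple lines.}
For $i\sim j$, the forms $\la_i,\la_i',\la_j,\la_j'$ span a space of dimension 3 whenever $\la$ is near $\la^0$ and $L(\la)\in\sR(\La)$. The linear relation between them is given by $3\times3$ minors. Its first two terms give a linear form $\la_{ij}$, polynomial of degree 4 in $\la$, which for such $\la$ is an equation of the plane spanned by $L_i(\la)$ and $L_j(\la)$.

Let each $h_i$ run over $\{\la_i,\la_i'\}$, and consider the products
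\begin{equation}\label{products}
\prod_i h_i\qquad\text{and}\qquad \la_{ij}\prod_{t\neq i,j}h_t\quad(i\sim j).
\end{equation}
Until Step 5 we take $\la=\la^0$. These products have degree $\leq a$. Since no three lines are concurrent, they generate the ideal sheaf of the nodal curve $\bigcup L_i$.

Let $F$ be a general form of degree $s$ in the ideal which they generate. The surface $S=\{F=0\}$ is smooth. Away from the lines this is Bertini's theorem. A singularity at a given smooth point of $\bigcup L_i$ imposes two conditions on $F$, and a singularity at a node imposes one.

Let $H$ be the plane class of $S$, and let
$$D=\sum a_iL_i\subset S.$$
At each point of $S$ one of $\la_i,\la_i'$ is a local equation of $L_i$. Hence the ideal sheaf $\sI_D$ in $\PP^3$ is generated by
\begin{equation}\label{generators}
F\qquad\text{and the products}\qquad\prod_ih_i^{a_i}.
\end{equation}
In particular $|aH-D|$ has no base points. Since $K_S=(s-4)H$, Kodaira's theorem shows that $\hol_S(jH-D)$ has no higher cohomology for $j\geq s+a-3$. From the sequence $0\ra\hol_{\PP^3}(-s)\ra\sI_D\ra\hol_S(-D)\ra0$ we get
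\begin{equation}\label{vanishing}
H^1(\sI_D(j))=0,\qquad H^1(\hol_D(j))=H^2(\sI_D(j))=0\qquad\text{for } j\geq k_1-4.
\end{equation}

The choice of the $a_i$ and of $s$ was made for the next lemma.

\begin{lem}\label{rigid}
Let $\sD\subset\De\times\PP^3$ be a flat family of curves over a disc, with central fibre $D$. For small $t$ the cycle of $\sD_t$ is $\sum a_iL_{i,t}$, where $L_{i,t}$ is a line tending to $L_i$. Moreover $L_{i,t}$ meets $L_{j,t}$ whenever $i\sim j$.
\end{lem}

{\em Proof of the lemma.}
We shrink $\De$ whenever necessary. Consider a divisor $B=\sum b_iL_i$ on $S$ with $0\leq b_i\leq a_i$. Since $L_i^2=2-s$, adjunction gives
$$\chi(\hol_B)=(s-2)\sum_i\binom{b_i}{2}+\deg B-\sum_{i<j,\ i\sim j}b_ib_j.$$
The last sum is at most $\frac12\cdot20\cdot21\cdot a<s-2$. Therefore
\begin{equation}\label{chi}
\chi(\hol_B)>\deg B\qquad\text{as soon as some } b_i\geq2.
\end{equation}

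The space $\sD_{\rm red}$ is flat over $\De$. Its general fibre is a reduced curve, so the Euler characteristic of that fibre is at most its degree. The same inequality then holds for the central fibre $D'$ of $\sD_{\rm red}$, which is a subscheme of $D$ with the same support. Removing the embedded points of $D'$ we obtain a divisor $B$ as above, with all $b_i\geq1$, and
$$\chi(\hol_B)\leq\chi(\hol_{D'})\leq\deg D'=\deg B.$$
By (\ref{chi}), all the $b_i$ are equal to 1.

Let $\sD^\alpha$ be the irreducible components of $\sD_{\rm red}$, and let $\mu_\alpha$ be their multiplicities in $\sD$. For the central fibres we have equalities of cycles
$$\sum_\alpha\sD_0^\alpha=\sum_iL_i,\qquad\sum_\alpha\mu_\alpha\sD^\alpha_0=\sum_ia_iL_i.$$
So each $L_i$ occurs in exactly one $\sD_0^\alpha$, with multiplicity one, and then $a_i=\mu_\alpha$. The lines which occur in a given $\sD_0^\alpha$ have the same $a_i$, hence are pairwise disjoint. Over a smaller disc, $\sD^\alpha$ therefore splits into disjoint families of degree one. It follows that $\sD_{\rm red}$ is a union of families of lines $\sL_i=(L_{i,t})_t$, where $\sL_i$ has multiplicity $a_i$ in $\sD$.

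Finally let $i\sim j$ and $p=L_i\cap L_j$. Near $(0,p)$ the space $\sD$ is supported on $\sL_i\cup\sL_j$. It is Cohen--Macaulay of dimension 2, being flat over $\De$ with Cohen--Macaulay fibre. By Hartshorne's connectedness theorem \cite{hartshorne}, $\sL_i\cap\sL_j$ contains a curve through $(0,p)$. This curve meets the central fibre only in $p$, so it maps onto a neighbourhood of $0\in\De$.
\qed

\medskip
{\bf Step 3: the smooth curve.}
Let $G_1,G_2$ be general forms of degrees $k_1,k_2$ in the ideal generated by the forms (\ref{generators}). By Bertini's theorem $Z=\{G_1=G_2=0\}$ is a curve, smooth outside $D$. Let $C$ be the curve linked to $D$ by $Z$. Its degree is $k_1k_2-a=d$.

We check, as in \cite{ps}, that $C$ is smooth. At a point $p\in D$ write $\sI_D=(f,g)$, where $f$ comes from $F$ and $g$ from one of the products in (\ref{generators}). Write $G_i=\alpha_if+\beta_ig$, with $\alpha_i,\beta_i$ depending linearly on the coefficients used to form $G_i$. As $k_i>s$, the 1-jets of the $\alpha_i,\beta_i$ at $p$ take arbitrary values.

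Put $\vartheta=\alpha_1\beta_2-\alpha_2\beta_1$. By (\ref{colon}), $p$ is a singular point of $C$ only if $\vartheta(p)=0$ and $dG_1,dG_2,d\vartheta$ have rank $\leq1$ at $p$. The first condition defines an irreducible hypersurface in the space of jets. The second does not hold identically on it: take $\alpha_1=1$, $\beta_1=\alpha_2=0$, $\beta_2(p)=0$, and $d\beta_2$ independent of $df$. So the bad choices for a given $p$ have codimension $\geq2$. Since $p$ varies in a curve, $C$ is smooth.

By (\ref{rao}) and (\ref{vanishing}),
\begin{equation}\label{postulation}
H^0(\sI_C(j))=H^0(\sI_Z(j)),\qquad H^1(\sI_C(j))=0\qquad\text{for } j\leq k_2.
\end{equation}
Taking $j=0$ and $j=1$, we see that $C$ is connected and is not contained in a plane.

\medskip
{\bf Step 4: the map $\rho$.}
Let $(C_t)_{t\in T}$ be the family of lemma \ref{family}. By (\ref{postulation}) and base change, the spaces $H^0(\sI_{C_t}(k_i))$ form vector bundles on $T$, after shrinking $T$. So $G_1,G_2$ extend to holomorphic families $G_{1,t},G_{2,t}$, which define complete intersections $Z_t\supset C_t$.

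Moreover, {\em $Z_t$ is the only complete intersection of type $(k_1,k_2)$ containing $C_t$.} Indeed, by (\ref{postulation}) and a comparison of dimensions, the ideal of any such complete intersection is generated by $H^0(\sI_{C_t}(k_1))$ and $H^0(\sI_{C_t}(k_2))$.

The Chow form of $Z_t$ is the resultant $\Res(G_{1,t},G_{2,t},u_0,u_1)$. By remark \ref{division} we obtain a holomorphic map
$$\psi\colon T\ra\PP(W_a),\qquad\psi(t)=[Z_t-C_t].$$
Consider also the map
$$\iota\colon G(1,3)^m\ra\PP(W_a),\qquad(L_i')_i\mapsto\Big[\prod\Phi_{L_i'}^{a_i}\Big].$$
It is an immersion at $\La$. In fact the $\Phi_{L_i}$ are irreducible and pairwise non proportional, so $\sum a_i\dot\Phi_i/\Phi_{L_i}$, with $\dot\Phi_i\in W_1$, is constant only if each $\dot\Phi_i$ is a multiple of $\Phi_{L_i}$. Hence $\iota$ identifies $(\sR(\La),\La)$ with a closed analytic germ $\sR'$ in $\PP(W_a)$.

We claim that $\psi$ maps the germ of $T$ into $\sR'$. As $\psi^{-1}(\sR')$ is an analytic subgerm, it suffices to check this along each holomorphic arc $(\De,0)\ra(T,[C])$. Over the arc, the curves $C_t$ form a smooth surface in $\De\times\PP^3$, contained in the complete intersection formed by the $Z_t$. The linked surface $\sD$ is Cohen--Macaulay and has fibres of dimension one, so it is flat over $\De$. Formula (\ref{colon}) commutes with restriction to the fibres. Thus $\sD_t$ is linked to $C_t$ by $Z_t$, and in particular $\sD_0=D$. The claim now follows from lemma \ref{rigid}.

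We define $\rho=\iota^{-1}\circ\psi$.

\medskip
{\bf Step 5: the map $\varphi$.}
We wrote $F$ as a combination of the products (\ref{products}), and $G_1,G_2$ as combinations of the forms (\ref{generators}). Keep the coefficients of these combinations fixed, and let $\la$ vary. This gives forms $F(\la),G_1(\la),G_2(\la)$, polynomial of degree $O(a)$ in $\la$. Apply remark \ref{division} to
$$A(\la)=\Res(G_1(\la),G_2(\la),u_0,u_1),\qquad B(\la)=\prod_i\det(\la_i,\la_i',u_0,u_1)^{a_i},$$
and let $\varphi={\rm adj}(M)\,\tau(A)$. Its degree is $O(a(k_1+k_2)\dim W_d)=O(d^5)$, and $[\varphi(\la^0)]=[C]$.

Let $\la$ be near $\la^0$, with $L(\la)\in\sR(\La)$. Then $F(\la)$ defines a smooth surface containing all the lines $L_i(\la)$. The complete intersection $Z(\la)=\{G_1(\la)=G_2(\la)=0\}$ contains the divisor $\sum a_iL_i(\la)$ of that surface. Therefore $\varphi(\la)$ is the Chow form of the effective cycle
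$$Z(\la)-\sum a_iL_i(\la).$$
This cycle is $C_t$, where $t=[\varphi(\la)]\in T$. By the uniqueness in Step 4, $Z(\la)=Z_t$. Hence $\psi(t)=\iota(L(\la))$, that is, $\rho(t)=L(\la)$.
\qed

\subsection{Part II: from equations to configurations of lines}

\begin{defin}
A {\bf program} of length $\sigma$ is a sequence of polynomials $v_1,\dots,v_\sigma$ in $x_1,\dots,x_q$, where $v_i=x_i$ for $i\leq q$, and each later term is the sum, difference or product of two earlier terms (possibly equal).

A germ $(Y,y^0)\subset\CC^q$, with $y^0\in\ZZ^q$, has {\bf size} $\leq\sigma$ if it is, as a set, the germ of the common zeros of some of the terms of such a program.
\end{defin}

\begin{theo}\label{universal}
There is a constant $c_2$ with the following property. Let $(Y,y^0)$ have size $\leq\sigma$, and let $d\geq c_2\sigma^2$. Then $(Y,y^0)$ is a retract of degree $\leq2^\sigma d^{c_2}$ of $(\sC_{1,d}(\PP^3),[C])$, for some smooth connected curve $C$ not contained in a plane.
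\end{theo}

\Proof
The method goes back to von Staudt and Mn\"ev. Their plane configurations are not admissible, and we use rulings of quadrics instead.

\medskip
{\bf Step 1: cross ratios.}
Represent each term of the program as a difference $v=v^+-v^-$. The $x_i^\pm$ are independent variables, and
$$(v+w)^\pm=v^\pm+w^\pm,\qquad(v-w)^\pm=v^\pm+w^\mp,\qquad(vw)^\pm=v^+w^\pm+v^-w^\mp.$$
An equation $v=0$ becomes $v^+=v^-$. Give a name $\xi_i$ to each of the $x_j^\pm$ and to each intermediate result. We obtain $O(\sigma)$ variables and $O(\sigma)$ relations of the types
$$\xi_k=\xi_i+\xi_j,\qquad\xi_k=\xi_i\xi_j,\qquad\xi_i=\xi_j.$$
We include the trivial relation $\xi_i=\xi_i$ for every $i$. Let $\Sigma$ be the set of solutions.

Fix a large integer $b$. Putting $x_i^-=b$, $x_i^+=x_i+b$ and performing the operations, we get a polynomial map $x\mapsto\xi(x)$ of degree $\leq2^\sigma$. It sends $(Y,y^0)$ to $(\Sigma,\xi^0)$, where $\xi^0=\xi(y^0)$. The map $x_i=x_i^+-x_i^-$ sends $(\Sigma,\xi^0)$ to $(Y,y^0)$ and is a left inverse. All coordinates of $\xi^0$ are integers $\geq2$, so at $\xi^0$ each sum or product is larger than both its arguments.

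Write $\cong$ for projective equivalence of ordered quadruples in $\PP^1$. Near $\xi^0$ the three types of relations are equivalent, respectively, to
\begin{align*}
(\infty,0,\xi_i,\xi_k)&\cong(\infty,\xi_k,\xi_j,0),\\
(\infty,0,1,\xi_i)&\cong(\infty,0,\xi_j,\xi_k),\\
(\infty,0,1,\xi_i)&\cong(\infty,0,1,\xi_j).
\end{align*}

\medskip
{\bf Step 2: a graph.}
Take one vertex for each of the two sides of each relation, and call these the main vertices. The {\em marks} of a main vertex are the symbols $\infty,0,1$ and the one or two variables in its quadruple. They have distinct values at $\xi^0$.

Each edge will match four marks at one end with four marks at the other. Join the two sides of each relation by an edge matching their quadruples. For each variable $\xi_i$, order the main vertices in which it occurs, and join consecutive ones by an edge matching $(\infty,0,1,\xi_i)$ with itself. Finally subdivide each edge by a new vertex, whose marks are a copy of the four matched marks at one of the two ends.

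The resulting graph is bipartite and has no multiple edges. It has $O(\sigma)$ vertices, each of valence $\leq5$. Because of the trivial relations, every mark is used by some edge. For $\xi\in\Sigma$ near $\xi^0$, the two quadruples of values along each edge are projectively equivalent.

\medskip
{\bf Step 3: the configuration.}
We work in the dual space $\PP(V^\vee)$, and construct three kinds of lines depending on $\xi$.

For each vertex $v$ fix a general linear map $j_v\colon\CC^2\ra V^\vee$. Its image is a line $E_v$, the {\em carrier} of $v$. The values of the marks give {\em marked points} on $E_v$.

For each edge $e=vv'$, the four lines which join matched points of $E_v$ and $E_{v'}$ are the {\em rungs} of $e$.

Let $g_e(\xi)$ be a $2\times2$ matrix, polynomial of bounded degree in $\xi$ and invertible at $\xi^0$, which sends the first three matched values at $v$ to those at $v'$. Fix a general constant $\epsilon_e$. The {\em rail} of $e$ is the line which is the image of $j_v+\epsilon_e\,j_{v'}\,g_e(\xi)$.

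For $\xi\in\Sigma$ near $\xi^0$, the matrix $g_e(\xi)$ matches the fourth values too. The rungs of $e$ then lie in one ruling of a smooth quadric $Q_e$, while $E_v$, $E_{v'}$ and the rail lie in the other. So the following pairs meet:

i) a carrier and a rung ending on it,

ii) two rungs ending at the same marked point,

iii) a rail and a rung of the same edge.

\smallskip
{\bf Claim.} {\em For $\xi=\xi^0$ the lines are distinct, no other pairs meet, and no three lines are coplanar.}

\smallskip
As the $j_v$ are general, a set of marked points with at most two on each carrier is a set of general points of $\PP(V^\vee)$. Carriers and rungs are spanned by pairs of marked points. It follows that they are distinct, and that they meet only in cases i) and ii).

Now choose the rails one after the other. A general line in the ruling of $Q_e$ containing $E_v$ misses any given line, unless that line belongs to the opposite ruling. In that case the given line meets both $E_v$ and $E_{v'}$. Among the lines already chosen, only the rungs of $e$ do so: the graph has no multiple edges, and by induction the earlier rails meet no carrier. So a rail meets only the rungs of its edge.

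Three coplanar lines meet pairwise. None of them is a rail, because the rungs of one edge are pairwise skew, and at most one is a carrier. If they are a carrier and two rungs, the common end of the rungs lies on that carrier, since otherwise the rungs would belong to the same edge. If they are three rungs, they have a common end, since the graph has no triangles. In both cases the three lines pass through one marked point, and the rungs among them lead to distinct carriers. The three lines therefore contain four general points, and are not coplanar. This proves the claim.

\smallskip
A carrier meets at most 20 other lines, a rung at most 11, and a rail 4. Duality preserves incidence of lines, and exchanges coplanar triples with concurrent triples. So for $\xi=\xi^0$ the dual lines form an admissible configuration $\La$ of $m=O(\sigma)$ lines in $\PP^3$.

Each of our lines comes with two vectors spanning it. This gives a polynomial map $\xi\mapsto\la(\xi)\in(V^\vee)^{2m}$ of bounded degree, with $L(\la(\xi))\in\sR(\La)$ for $\xi\in\Sigma$ near $\xi^0$.

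\medskip
{\bf Step 4: recovering $\xi$.}
Take any point of $\sR(\La)$ near $\La$, and view it again in the dual space. The lines which passed through a given marked point still meet pairwise, and no three of them are coplanar. Hence they still pass through one point. This defines the marked points of the new configuration, as holomorphic functions on $(\sR(\La),\La)$.

The rungs of an edge meet three skew lines, namely the two carriers and the rail. So they lie in a ruling of the quadric containing these three lines, and they cut the two carriers in projectively equivalent quadruples.

On the carrier of a main vertex take the coordinate for which the points marked $\infty,0,1$ have these values. Let $\xi_i$ be the coordinate of the point marked $\xi_i$. The edges attached to the variable $\xi_i$ show that this number does not depend on the vertex. The edges attached to the relations show that $\xi\in\Sigma$. We obtain a holomorphic germ $(\sR(\La),\La)\ra(\Sigma,\xi^0)$ which is a left inverse of $\xi\mapsto L(\la(\xi))$.

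It remains to apply proposition \ref{curves} with $\la^0=\la(\xi^0)$. The required polynomial map is $x\mapsto\varphi(\la(\xi(x)))$, and the retraction is the composition
$$(\sC_{1,d}(\PP^3),[C])\ra(\sR(\La),\La)\ra(\Sigma,\xi^0)\ra(Y,y^0).$$
\qed

\subsection{Part III: the choice of the equations}

We use the examples of Mayr and Meyer \cite{mm}, in the homogeneous form due to Bayer and Stillman \cite{bs} (see also \cite[Section 3]{bm}).

\smallskip
{\em There is a constant $\kappa$ such that, for every $\ell\geq1$, there is a homogeneous ideal of $\CC[x_1,\dots,x_\mu]$, with minimal generators $f_1,\dots,f_\nu$ and $\mu,\nu\leq\kappa\ell$, having these properties. Each $f_i$ is a monomial or a difference of two monomials, homogeneous of degree between $1$ and $\kappa$. The module
$$\Syz=\Big\{(g_1,\dots,g_\nu)\ \Big|\ \sum g_if_i=0\Big\}$$
is not generated by vectors all of whose entries have degree $<2^{2^\ell}$.}

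\smallskip
Following McCullough and Peeva \cite{mp}, we consider the spectrum of the Rees-like algebra of this ideal:
$$Y_\ell=\{(x,\ t f(x),\ t^2)\ |\ x\in\CC^\mu,\ t\in\CC\}\subset\CC^\mu\times\CC^\nu\times\CC,$$
with coordinates $(x,y,z)$. It is closed and irreducible, being the image of $\CC^{\mu+1}$ under a finite map.

\begin{lem}\label{hard}
If $(Y_\ell,0)$ is a retract of degree $\leq e$ of $(X,p)$, then $e\,\delta(X,p)\geq2^{2^\ell}$.
\end{lem}

\Proof
Let $P$ be the prime ideal of $Y_\ell$. For $h\in P$ put
$$\partial h=\Big(\frac{\partial h}{\partial y_i}(x,0,0)\Big)_{i=1,\dots,\nu}.$$
The terms of order 0 and 1 in $t$ of the identity $h(x,tf(x),t^2)=0$ show that $h(x,0,0)=0$ and $\partial h\in\Syz$. In particular $\partial(gh)=g(x,0,0)\,\partial h$. The map $\partial\colon P\ra\Syz$ is onto, since $\sum g_iy_i\in P$ for $(g_i)\in\Syz$.

The entries of a syzygy vanish at the origin, because the $f_i$ are minimal generators. Also $h(0,0,z)=0$ for $h\in P$, because $f(0)=0$. So the elements of $P$ have no linear terms, and lemma \ref{retract} applies.

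We get polynomials $h_j$ of degree $\leq e\,\delta(X,p)$ generating the ideal of the germ $(Y_\ell,0)$. They belong to $P$, as $Y_\ell$ is irreducible. By faithful flatness they generate the localization of $P$ at the origin. Hence the $\partial h_j$ generate the localization of $\Syz$ at the origin. Their homogeneous components then generate the graded module $\Syz$, and the inequality follows.
\qed

\begin{lem}\label{easy}
There are $q'$ and $w^0\in\ZZ^{q'}$ such that the germ $(Y_\ell\times\CC^{q'},(0,w^0))$ has size $\leq c_3\ell$, for a constant $c_3$.
\end{lem}

\Proof
The equations $y_iy_j=zf_if_j$ define $Y_\ell$ as a set, and give size $O(\ell^2)$. To reach linear size we use a device of Valiant. By \cite{valiant} there is a directed acyclic graph with $2\nu$ inputs, $2\nu$ outputs and $q'=O(\nu)$ edges, in which, for every $k$, any $k$ inputs can be joined to any $k$ outputs by $k$ vertex disjoint paths.

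Attach a variable $w_e$ to each edge, and keep only $\nu$ of the inputs. Let $A(w)$ be the $2\nu\times\nu$ matrix whose entries are the sums, over the paths from an input to an output, of the products of the $w_e$ along the path. The product of $A(w)$ with a vector is computed along the graph in $O(\nu)$ operations.

No $\nu\times\nu$ minor of $A(w)$ vanishes identically. Indeed, putting $w_e=1$ on a system of disjoint paths and $w_e=0$ elsewhere turns the corresponding submatrix into a permutation matrix. Choose $w^0\in\ZZ^{q'}$ at which all these minors are non zero, and consider the equations
$$\big(A(w)\,y\big)_j^2=z\,\big(A(w)f(x)\big)_j^2,\qquad j=1,\dots,2\nu.$$
They are computed by a program of length $O(\ell)$, and they hold on $Y_\ell\times\CC^{q'}$.

Conversely, take a solution with $w$ near $w^0$, and write $z=t^2$. One of the two vectors $A(w)(y\pm tf(x))$ has at least $\nu$ zero coordinates. Hence $y=\mp tf(x)$, and $(x,y,z)\in Y_\ell$.
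\qed

\medskip
{\em Proof of theorem \ref{main}.}
Let $\ell$ be the largest integer with $c_2(c_3\ell)^2\leq d$. Apply theorem \ref{universal} to the germ of lemma \ref{easy}, then fix $w=w^0$ in $\varphi$ and forget $w$ in $\rho$. We find that
\begin{equation}\label{key}
(Y_\ell,0)\ \text{ is a retract of degree }\leq2^{O(\sqrt d)}\ \text{ of }\ (\sC_{1,d}(\PP^3),[C]).
\end{equation}
For general $r,n$, use lemma \ref{cone} with $(r',n')=(1,3)$. Replacing $\varphi$ by $\gamma\circ\varphi$ and $\rho$ by $\rho\circ[\pi]$, we get the same statement for $(\sC,p)$, where $p=[\gamma\Phi_C]$.

Since $Y_\ell$ is irreducible, its image under the rational map $[\varphi]$ lies in one irreducible component $X$ of $\sC$. Restricting $\rho$ to $X$, we get the same statement for $(X,p)$.

By lemma \ref{hard}, both $\delta(\sC,p)$ and $\delta(X,p)$ are at least $2^{2^\ell-O(\sqrt d)}$. As $\ell$ is of the order of $\sqrt d$, the theorem follows.
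\qed

\section{Equations for the variety of Cayley forms}

Let $Q$ be the equation of $G(1,3)\subset\PP^5$, and let $\{F,F\}=2Q(\nabla F)$ be the Cayley bracket of \cite{catanese}. Cayley's theorem (see \cite{catanese}) says that an irreducible $F\in W_d$ divides $\{F,F\}$ modulo $Q$ in exactly two cases. Either $F$ is the Chow form of a curve, or $F$ is {\em tangential}, meaning that its zero set is the closure of the set of tangent lines to a surface.

Let $\sH_d\cong W_d$ be the space of harmonic forms of degree $d$ on $\PP^5$. Catanese's model of the variety of Cayley forms is
$$\sC'_d=\big\{[F_0+QF_1]\in\PP(\sH_d\oplus Q\sH_{d-2})\ \big|\ \{F_0,F_0\}+2d\,F_0F_1\equiv0\pmod Q\big\}.$$
It is visibly the zero set of a system of quadrics. We give it the reduced structure.

The deformation of Chow forms to tangential forms is proposed in \cite{catanese} as a topic for study. For irreducible curves it can only occur in a plane.

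\begin{prop}\label{nolimit}
The Chow form of an irreducible curve $C\subset\PP^3$ which is not contained in a plane is not a limit of tangential forms.
\end{prop}

\Proof
Suppose that $[\Phi_C]$ is the limit of the tangential forms $[F_j]$ of surfaces $S_j$. Fix a line $M$ disjoint from $C$, and choose points $x_j\in M\cap S_j$. The form $F_j$ vanishes on a pencil of lines with vertex $x_j$: this is clear at a smooth point of $S_j$, and follows at every point by passing to the limit.

By compactness, $\Phi_C$ vanishes on a pencil whose vertex lies on $M$, hence outside $C$. The plane of this pencil contains infinitely many points of $C$, so it contains $C$.
\qed

\begin{cor}\label{cayleyforms}
For all large $d$ one has $\delta(\sC'_d)\geq2^{2^{c\sqrt d}}$, with a constant $c>0$. In particular the above quadrics define a non reduced scheme. So do the minors which express, in $\PP(W_d)$, that $F$ divides $\{F,F\}$ modulo $Q$.
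\end{cor}

\Proof
Let $C,\varphi,\rho$ be as in (\ref{key}). The elements of $W_d$ near $\Phi_C$ are irreducible. By Cayley's theorem and proposition \ref{nolimit}, such an element $F$ divides $\{F,F\}$ if and only if it is a Chow form.

The minors in question therefore define the set $\sC_{1,d}(\PP^3)$ near $[C]$. Their degree is $\dim W_{d-2}+2$, so the last assertion follows from theorem \ref{main}.

Next, exactly one point $p'\in\sC'_d$ has $[F_0]=[C]$, and the projection $[F_0+QF_1]\mapsto[F_0]$ maps the germ $(\sC'_d,p')$ into the Chow variety. Conversely, $F_1$ is the quotient of $-\{F_0,F_0\}$ by $2dF_0$ modulo $Q$. By remark \ref{division}, $[\varphi]$ lifts to a map into $\sC_d'$, given by polynomials whose degree is larger by a factor $O(\dim W_{d-2})$. Thus $(Y_\ell,0)$ is a retract of degree $\leq2^{O(\sqrt d)}$ of $(\sC'_d,p')$, and lemma \ref{hard} applies.
\qed

\section{Set theoretic equations for Chow varieties}

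By Brill's theorem \cite[Chapter 4, Section 2]{gkz}, a form of degree $d$ is a product of linear forms if and only if its coefficients satisfy certain equations of degree $d+1$. We extend this to cycles of any dimension by adding equations of degree 4.

For $\alpha\in V^\vee$ let $\partial_{i,\alpha}$ be the derivative with respect to $u_i$ in the direction $\alpha$. For $r\geq1$ put
$$\Omega_{\alpha\beta}=\partial_{0,\alpha}\partial_{1,\beta}-\partial_{0,\beta}\partial_{1,\alpha}.$$
This is John's operator \cite{john}. Its use below is in the spirit of the study of Chow forms by integral geometry, as in \cite{meo}. The rank one condition which appears in the proof is the coisotropy condition of \cite{G-M} and \cite{gkz}.

\begin{prop}\label{quartics}
Let $r\geq1$. A non zero $\Phi\in W_d$ is a Chow form if and only if

1) $\Phi(\,\cdot\,,u_1,\dots,u_r)$ is a product of linear forms for all $u_1,\dots,u_r$, and

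2) $\Omega_{\alpha\beta}^2\log\Phi=0$ for all $\alpha,\beta\in V^\vee$.
\end{prop}

\Proof
A Chow form satisfies 1), the factors corresponding to the points of the cycle on $u_1=\dots=u_r=0$. To prove 2) we fix general $u_2,\dots,u_r$. By additivity we may then assume that $\Phi(u_0,u_1)$ is the Chow form of an irreducible curve.

Let $(u_0,u_1)$ vary near a general pair, so that $u_1=0$ meets the curve transversally in smooth points $p_j$. Then $\partial_{0,\alpha}\log\Phi=\sum_j(\alpha/u_0)(p_j)$. Lift the branch at $p_j$ to $V$, so that linear forms become functions of a local parameter $\tau$. The derivative $\partial_{1,\beta}$ of the parameter of $p_j$ is $-\beta/u_1'$. Therefore
$$\Omega_{\alpha\beta}\log\Phi=\sum_j\frac{\alpha\beta'-\beta\alpha'}{u_0\,u_1'}(p_j)=\frac1{2\pi i}\sum_j\oint\frac{\alpha\beta'-\beta\alpha'}{u_0\,u_1}\,d\tau,$$
where the contours are small fixed circles. For each fixed $\tau$ the operator $\Omega_{\alpha\beta}$ annihilates $1/(u_0u_1)$, and 2) follows.

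Conversely assume 1) and 2), and let $G$ be an irreducible factor of $\Phi$, of multiplicity $k$. It satisfies 1), and by symmetry it does so in each argument. The leading polar term of $\Omega_{\alpha\beta}^2\log\Phi$ along $G=0$ is
$$-6k\,\big(\partial_{0,\alpha}G\,\partial_{1,\beta}G-\partial_{0,\beta}G\,\partial_{1,\alpha}G\big)^2/G^4.$$
Hence, again by symmetry, the vectors $\partial G/\partial u_i\in V$ are pairwise proportional on $G=0$. They are all non zero on a dense open subset $U$ of this hypersurface, where they define a point $x(u)\in\PP^n$. Euler's formula gives $u_i(x(u))=0$ for each $i$.

Let $u\in U$ and $x=x(u)$. Exactly one linear factor of $G(\,\cdot\,,u_1,\dots,u_r)$ vanishes at $u_0$, and it is evaluation at $x$. So if we move $u_0$ slightly among the forms vanishing at $x$, we stay in $U$ and $x(u)$ does not change. Doing this in each argument in turn, we see that $G$ vanishes on all nearby tuples of forms vanishing at $x$, and therefore on all such tuples.

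Let $Z$ be the closed set of the points $x$ with this last property. We have shown that $\{G=0\}$ is the set of the $u$ having a common zero on $Z$. Since this set is an irreducible hypersurface, it comes from one component of $Z$, necessarily of dimension $r$. Thus $G$ is a Chow form, and so is $\Phi$.
\qed

\begin{theo}\label{set}
For $d\geq2$ and $0\leq r\leq n-2$,
$$\lfloor d/2\rfloor+2\ \leq\ \dset\big(\sC_{r,d}(\PP^n)\big)\ \leq\ \max(d+1,4).$$
\end{theo}

\Proof
For $r=0$ the upper bound is Brill's theorem. For $r\geq1$, condition 1) of proposition \ref{quartics} is given by equations of degree $d+1$. Condition 2), multiplied by $\Phi^4$, is given by equations of degree 4.

By lemma \ref{cone}, the set $\sC_{0,d}(\PP^2)$ is a linear section of $\sC_{r,d}(\PP^n)$. So it suffices to prove the lower bound for products of linear forms in three variables $x,y,z$. In the chart where $x^d$ has coefficient 1, write
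$$\prod_{i=1}^d(x+b_iy+b_i'z)=\sum e_{jk}\,x^{d-j-k}y^jz^k,$$
and give $e_{jk}$ the weight $j+k$. The ideal of relations among the $e_{jk}$, $j+k>0$, is homogeneous for this grading.

There is no relation of weight $\leq d$. Indeed, taking logarithms gives an invertible substitution, preserving weights, between the $e_{jk}$ and the power sums $\sum_ib_i^j(b_i')^k$ with $1\leq j+k\leq d$. A product of $h\leq d$ power sums is a non zero multiple of the corresponding monomial symmetric function, which involves $h$ indices $i$, plus terms involving fewer indices. So these products are linearly independent.

Now consider the pencil
$$x^{d-2}(x^2+t\,yz).$$
The parameter $t$ has weight 2, so every equation of the Chow variety vanishes to order $\geq\lfloor d/2\rfloor+1$ at $t=0$. It also vanishes at $t=\infty$. An equation of degree $\leq\lfloor d/2\rfloor+1$ therefore vanishes on the whole pencil, whose general member is not a product of linear forms.
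\qed

We end by combining the two theorems. Let $\reg X$ denote the Castelnuovo--Mumford regularity of the ideal of $X$. The largest degree of a minimal generator of this ideal lies between $\delta(X)$ and $\reg X$.

\begin{cor}\label{regularity}
Fix $r,n$ with $1\leq r\leq n-2$, and let $\sC=\sC_{r,d}(\PP^n)$.

1) For large $d$, with an implied constant depending on $n$,
$$c\sqrt d\ \leq\ \log_2\log_2\delta(\sC)\ \leq\ \log_2\log_2\reg\sC\ \leq\ \dim\sC+O(\log d).$$
The right hand side is bounded by a polynomial in $d$, and is $O(d^2)$ for space curves.

2) As $d$ varies, the regularity of the irreducible components of $\sC$ is not bounded by any polynomial in their degree. For space curves this is true already for components whose general member is smooth and connected.
\end{cor}

\Proof
Let $A$ be the sum of the degrees of the irreducible components of $\sC$. By theorem \ref{set} and the refined B\'ezout inequality \cite[Section 12.3]{fulton}, we have $A\leq(d+1)^{\dim W_d}$ for $d\geq3$. Here $\dim W_d$ is a polynomial in $d$.

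Hoa \cite[Theorem 1.5]{hoa} proved that the ideal of a reduced projective scheme of dimension $N\geq1$ and degree $e$, whose components have total degree $A$, has regularity at most $\big(\binom e2+A\big)^{2^{N-1}}$. This is at most $A^{2^N}$, which gives the upper bound in 1). The lower bound is theorem \ref{main}, and $\dim\sC_{1,d}(\PP^3)=O(d^2)$ by \cite{eh}.

For the component $X$ of theorem \ref{main}, $\log_2\deg X\leq\log_2A$ is bounded by a polynomial in $d$, while $\log_2\reg X\geq2^{c\sqrt d}$. For space curves $X$ contains a smooth connected curve, so its general member is smooth and connected. This proves 2).
\qed

\end{document}
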